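# Rounding Planar Multiflows via Shortest Path Decompositions

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the rounding of multicommodity flows in planar graphs. We prove that if $k$ unit demands can be routed fractionally in a planar graph with integer capacities, then they can be routed on single paths with congestion $O(\log^* k)$. To our knowledge, the best previous bound for $n$-vertex planar graphs was $O(\log n/\log\log n)$, which randomized rounding gives in every graph.

As a corollary, congestion minimization in planar graphs has an $O(\log^* n)$-approximation. Together with the recent constant-distortion embedding of planar metrics into $\ell_1$, our theorem also shows that the cut condition guarantees an integral routing with congestion $O(\log^* n)$. This comes within a $\log^* n$ factor of the planar case of a conjecture of Chekuri, Shepherd and Weibel. The proof decomposes the dual graph along shortest paths, with a loss that does not depend on the depth of the decomposition.

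## 1 Introduction

Embeddings of graph metrics into $\ell_1$ owe much of their interest to routing. Consider an undirected $n$-vertex graph with positive integer capacities $c(e)$ and unit demands $(s_1,t_1),\dots,(s_k,t_k)$. A *fractional routing* sends a unit flow from each $s_i$ to $t_i$, and an *integral routing* uses one path per demand. The *load* of an edge is the total flow on it, and the *congestion* is the largest ratio of load to capacity. The *cut condition* requires that no cut separates more demands than its capacity.

The *flow-cut gap* of a graph is the worst congestion that a fractional routing may need when the cut condition holds. It equals the worst $\ell_1$ distortion of a shortest path metric on the graph [LLR95, GNRS04]. Gupta, Newman, Rabinovich and Sinclair [GNRS04] conjectured that it is bounded for planar graphs. Rao [Rao99] proved a bound of $O(\sqrt{\log n})$. Abraham, Filtser, Gupta and Neiman [AFGN18] reproved this bound using shortest path decompositions, and asked whether their method could advance the conjecture. A recent preprint [Ope26] proves the conjecture.

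These results produce fractional routings. The classical planar theorems, for terminals on one face [OS81] and for demands that can be drawn without crossings [Sey81], produce integral routings with congestion at most 2. Chekuri, Shepherd and Weibel [CSW13] conjectured that the cut condition gives an integral routing of constant congestion in all planar graphs. What separates this from [Ope26] is a rounding problem. For that problem we know of no bound for planar graphs better than the general $O(\log n/\log\log n)$ of Raghavan and Thompson [RT87].

### 1.1 Our Results

Let $\log^{(0)}k=\max\{2,k\}$ and $\log^{(j)}k=\max\{2,\log\log^{(j-1)}k\}$. Our main result is the following trade-off.

**Theorem 1 (Planar Rounding).** *Suppose that $k$ unit demands have a fractional routing of congestion at most 1 in a planar graph with positive integer capacities. For every $j\ge1$, they have an integral routing in which each edge $e$ has load*
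$$O\big(j\cdot c(e)+\log^{(j)}k\big).$$
*In particular, they have an integral routing of congestion $O(\log^*k)$. It can be found in randomized polynomial time.*

*Remark.* One may replace $k$ by $n$. Merge demands with equal endpoints, decompose the flow into $n^{O(1)}$ paths, and route the integer part of each path's weight. Only $n^{O(1)}$ unit demands remain.

**Corollary 1.** *The minimum congestion of an integral routing in a planar graph can be approximated within $O(\log^*n)$.*

In general undirected graphs, a ratio of $(\log\log n)^{1-\varepsilon}$ is impossible unless NP has randomized quasi-polynomial time algorithms [AZ07].

**Corollary 2.** *If a planar instance satisfies the cut condition, then it has an integral routing of congestion $O(\Gamma\log^*n)$, where $\Gamma$ is the flow-cut gap of the graph. By [Ope26], this is $O(\log^*n)$.*

Theorem 1 and Corollary 1 do not use [Ope26]. Rao's bound and Theorem 1 with $j=2$ already give congestion $O(\sqrt{\log n})$ under the cut condition. We do not obtain the constant conjectured in [CSW13].

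| Planar graphs | Our results | Previous results |
|---|---|---|
| Rounding and approximation ratio | $O(\log^*n)$ | $O(\log n/\log\log n)$ [RT87] |
| Minimum capacity sufficient for $O(1)$ rounding | $\log^{(j)}n$, any fixed $j$ | $\log n$ [RT87] |
| Integral congestion under the cut condition | $O(\log^*n)$, using [Ope26] | $O(\log n/\log\log n)$ [Rao99, RT87] |

Our main step is a bound that depends on the radius of the dual graph and not on its size.

**Theorem 2 (Small Dual Radius).** *Let $R,c\ge2$, and let $G$ be a connected plane graph whose dual is simple and has radius at most $R$. If unit demands have a fractional routing with all loads at most $c$, then they have an integral routing with all loads $O(c+\log^5(Rc))$.*

### 1.2 Technical Ideas

**Small radius.** We cut the graph recursively along shortest paths of the dual, as in [LT79, Tho04, AFGN18]. Each step creates polynomially many regions in $Rc$, but the recursion can be arbitrarily deep. We round a demand at random when its flow is first cut. This loses a constant factor, once, and breaks the demand into pieces that run between boundary points of smaller regions.

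The pieces must then pass through all deeper levels with no further multiplicative loss. Since their endpoints lie on one face, the Okamura–Seymour theorem applies. We replace each subregion by an integral arrangement of chords that approximates its cuts additively, and route exactly in the resulting graph.

An additive error on a cut is paid for by extra capacity along a face that has just joined the boundary. This happens a bounded number of times per edge. A cut between two older faces cannot be paid for in this way. However, our decomposition leaves only boundedly many such cuts per region, and any excess on one of them comes from a path that crosses it twice. We remove the excess by shortcutting.

**All scales.** A fractional routing defines a Lipschitz map from the dual graph to the torus $\mathbb R^k/\mathbb Z^k$ with the $\ell_1$ metric. Rounding the routing amounts to finding a Lipschitz lift of this map to $\mathbb R^k$. Theorem 2 gives lifts on balls of radius $r$ with additive error $O(\log^5 r)$. We approximate the map at $O(\log^*k)$ scales, each polylogarithmic in the previous one, and lift the differences of consecutive approximations. Each approximation is built from the original map, so the losses add instead of multiplying.

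### 1.3 Other Related Work

Constant integral congestion under the cut condition is known for series-parallel graphs, and for $h$-outerplanar graphs with fixed $h$ [CSW13]. If only a constant fraction of the fractionally routable demands must be routed, constant congestion is achievable in all planar graphs [CKS09, SS11]. Randomized rounding can be improved when all flow paths are short [LRS98].

Several of our tools are standard. Representing planar flows by face potentials goes back to Hassin [Has81]. Small planar graphs that represent distances between boundary points appear in [CO20]. Our use of dyadic rectangles follows Beck [Bec81], and closing a vertex set under branching is standard in protrusion decompositions [FLMS12]. Extending maps over a cover, one family at a time, is familiar from the theory of Nagata dimension [LS05].

## 2 Preliminaries and Notation

We write $\|\cdot\|$ for the $\ell_1$ norm. Logarithms are to base 2, and all implicit constants are absolute. We use the following results.

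**Fact 1 [OS81].** *Let all terminals lie on one face of a plane graph, with real capacities and demands. If the cut condition holds, then a fractional routing of congestion at most 1 exists. If capacities and demands are integers, and at every vertex the incident capacities and demands have an even sum, then the routing can be integral.*

In a connected graph it suffices to check the cut condition on cuts with both sides connected.

**Fact 2 [RT87].** *In a graph with $m$ edges, a fractional routing of unit demands with loads $\beta(e)$ can be rounded to an integral routing with loads $O(\beta(e)+\log m)$.*

**Fact 3 [BF81].** *Suppose each element of a finite set lies in at most $t$ members of a set family. Any real weights on the elements can be rounded, each up or down, so that the weight of every member changes by at most $t$.*

**Fact 4 (Covers) [KPR93, OR15].** *There are constants $q,\kappa$ with the following property. For every $\sigma>0$, the vertices of a planar graph are covered by families $\mathcal U_1,\dots,\mathcal U_q$ of sets of diameter at most $\kappa\sigma$, such that distinct sets in the same family are more than $6\sigma$ apart.*

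**Fact 5 (Shortcut partitions) [CCL+24].** *For every $\rho>0$, a connected planar graph has a partition into clusters, each inducing a connected subgraph of diameter at most $\rho$, with the following property. After the clusters are contracted, vertices that were at distance $d$ are joined by a path of $O(\lceil d/\rho\rceil)$ edges.*

### 2.1 Flows as Maps into a Torus

Let $G$ be a connected plane multigraph with dual $X$. We identify each edge of $G$ with the edge of $X$ that crosses it, and fix an orientation. A routing is a map $f:E\to\mathbb R^k$ in which $f_i$ is a unit flow from $s_i$ to $t_i$, or a circulation if $s_i=t_i$. The load of $e$ is $\|f(e)\|$. An integer-valued routing contains a path for every demand, so we also call it integral.

For $u:V(X)\to\mathbb R^k$, put $\nabla u(e)=u(x)-u(y)$, where $x$ and $y$ are the faces to the left and right of $e$. By planar duality, the circulations are exactly the maps $\nabla u$.

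Let $\mathbb T=\mathbb R^k/\mathbb Z^k$, and for $a\in\mathbb T$ let $|a|$ be the least norm of a representative. A *lift* of a map into $\mathbb T$ is a map into $\mathbb R^k$ that reduces to it modulo $\mathbb Z^k$. A routing $f$ differs from an integral routing by a circulation. Hence there is a map $\phi:V(X)\to\mathbb T$, unique up to a constant, with $\nabla\phi=f \bmod \mathbb Z^k$. We call it the *phase* of $f$. The following is immediate.

**Observation 1.** *If $u$ is a lift of $\phi$, then $f-\nabla u$ is an integral routing. Conversely, every integral routing of the same demands equals $f-\nabla u$ for some lift $u$.*

A routing remains a routing when we pass to a connected subgraph of $X$, which contracts edges of $G$. It also remains one when we contract a forest of $X$ on which it vanishes, which deletes those edges from $G$.

## 3 Shortest Path Decompositions

In this section $X$ is a simple plane triangulation, and $G$ is its cubic dual. Let $T$ be a rooted spanning tree of $X$ of depth at most $R$. The edges outside $T$ form a spanning tree $T^*$ of $G$.

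For $e\in T^*$, let $B(e)$ consist of $e$ and the paths in $T$ from the root to the two endpoints of $e$ in $X$. It contains the fundamental cycle of $e$ in $X$. That cycle is the set of edges of $G$ between the two components of $T^*-e$.

**Definition 1 (Regions).** A *region* is a set $D\subseteq V(G)$ that is a singleton, or that induces a subtree of $T^*$ left by at most two edges of $T^*$. Let $B_D$ be the union of the sets $B(e)$ over the edges $e\in T^*$ leaving $D$, and let $G_D=G[D]-B_D$. A face of $G$ is *inner* for $D$ if all its edges lie in $G_D$.

The graph $G_D$ is connected, since it contains $T^*[D]$. Every edge with an end in $D$ lies in $G_D$ or in $B_D$.

Suppose $D\ne V(G)$ is not a singleton. Then $B_D$ is a connected subgraph of $X$ with at most $4R+2$ edges. It lies in one face of $G_D$, the *outer face*, and this face contains all of $G$ outside $G_D$.

The ends at $D$ of edges of $B_D$ are the *ports* of $D$. There are at most $8R+4$ ports, and they occur in a cyclic order around the outer face. The boundary walk of $G_D$ between two consecutive ports is an *arc*. Each arc follows a single face of $G$, which is not inner for $D$. A face gives at most 7 arcs, because it has degree at most 7 in $B_D$, a union of four root paths and two edges.

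**Lemma 1.** *If $D'\subseteq D$ are regions, then $G_{D'}\subseteq G_D$.*

*Proof.* Suppose $a\in B_D$ has both ends in $D'$. Then $a$ is an edge of $T$ on the root path of an endpoint $z'$ of some $e\in T^*$ leaving $D$. Let $z$ be the lower endpoint of $a$ in $T$. Let $e'$ be the edge of $T^*$ that leaves $D'$ in the direction of $e$.

The vertex $z$ is a corner of a triangle in $D'$, and its descendant $z'$ is a corner of a triangle beyond $e'$. These triangles lie on opposite sides of the fundamental cycle of $e'$. So the path of $T$ from $z$ to $z'$ meets that cycle. Hence $z$ is an ancestor of an endpoint of $e'$, and $a\in B(e')\subseteq B_{D'}$. ∎

**Definition 2 (Children).** Let $D$ be a non-singleton region. Let $Y_0\subseteq D$ be a nonempty set of *marked* vertices that includes every vertex with a port. Let $Y$ consist of $Y_0$ and the degree-3 vertices of the smallest subtree of $T^*[D]$ containing $Y_0$. The *children* of $D$ are the singletons of $Y$ and the components of $T^*[D]-Y$.

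We have $|Y|\le2|Y_0|$, so there are at most $8|Y_0|$ children. A component has at most two neighbors in $Y$ and carries no port of $D$. Thus the children are regions.

**Lemma 2 (Few Old Arcs).** *Let $C$ be a non-singleton region contained in a child of $D$. At most 14 arcs of $C$ follow faces that are not inner for $D$.*

*Proof.* If $D=V(G)$, all faces are inner. Otherwise, take a disc slightly larger than $G_D$ together with its inner faces. The smallest subtree containing $Y_0$, extended along the ports to the boundary of the disc, is a tree $S$. It cuts the disc into sectors, one for each arc of $D$. Inside the disc, the non-inner faces form thin strips along the arcs, one in each sector.

Let $D'$ be the child containing $C$. It contains no vertex of $Y$. So $T^*[D']$ either avoids $S$, or meets it in a path whose vertices all have degree 2 in $S$. A small neighborhood of $T^*[D']$ therefore meets at most two sectors. Hence at most two non-inner faces of $D$ are incident with $D'$. Each of them gives at most 7 arcs of $C$. ∎

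## 4 The Rounding Algorithm

We prove Theorem 2 from one lemma, whose proof is in Section 6.

Let $D$ be a non-singleton region. We partition $D$ into *cells* in one of two ways. Either the cells are the children of $D$, or each non-singleton child is further replaced by its own children. Let $F$ be the set of edges of $G_D$ that lie in no $G_C$ for a cell $C$. All ports of non-singleton cells belong to edges of $F$.

A *jump* is a pair of ports of a non-singleton cell. A *plan* for a demand is a walk between its terminals made of edges of $F$ and jumps. For $e\in G_C$, let $\mathrm{new}_{D,C}(e)\in\{0,1,2\}$ count the faces incident with $e$ that are inner for $D$ but not for $C$.

**Lemma 3 (Splitting Lemma).** *Let $Q\ge R$ bound the number of cells. Consider unit demands whose terminals are all singleton cells, with a fractional routing in $G_D$ of loads $\beta$. There are plans for these demands such that:*

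1. *Each $e\in F$ is used at most $\lambda\beta(e)+A$ times.*
2. *The jumps in each cell $C$, viewed as unit demands, have a fractional routing in $G_C$ with loads at most $\lambda\beta(e)+A\cdot\mathrm{new}_{D,C}(e)$.*

*Here $A=O(\log^5Q)$, and $\lambda$ is an absolute constant $\lambda_0\ge1$. If all terminals lie on the outer face of $G_D$, then one can take $\lambda=1$.*

**Preprocessing.** Let $f$ be the routing in Theorem 2. We may assume that the dual $X$ has at least three vertices, since otherwise $G$ has only one. Let $T$ be a shortest path tree of $X$ of depth at most $R$.

Choose $w$ that vanishes at the root and satisfies $\nabla w=f$ on $T$. Then $\|w(x)\|\le Rc$ for every $x$. The routing $g=f-\nabla w$ is supported on the spanning tree $T^*$, so it is integral.

Let $\Theta:\mathbb R\to\mathbb R$ vanish on $[-\frac14,\frac14]$, have slope 2 on $[\frac14,\frac34]$, and satisfy $\Theta(t+1)=\Theta(t)+1$. Replace $f$ by $f'=g+\nabla(\Theta\circ w)$, applying $\Theta$ coordinatewise. For an edge $e$ with left face $x$ and right face $y$,
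$$|f'_i(e)|=\big|\Theta(w_i(x)+g_i(e))-\Theta(w_i(y))\big|\le2|f_i(e)|.$$
On an edge of $T$, we have $f'_i(e)\ne0$ only if $|w_i|>\frac14$ at an endpoint. So each edge of $T$ is used by at most $M=8Rc$ demands.

Next, extend $X$ to a simple triangulation, keeping $T$. This expands each vertex of $G$ into a connected set of degree-3 vertices. Place each terminal anywhere in its set, and extend the flows over the new edges. The loads of the new edges will not matter.

Finally, make each flow acyclic. Every bridge of its support then carries a full unit, and we route that unit permanently. The remaining nontrivial components of the support form a chain, and each carries a unit flow between two distinct vertices. We treat these as separate demands. Now every support is connected and bridgeless, and each edge of $T$ still lies in at most $M$ supports. Let $\alpha(e)$ denote the load of these demands.

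**The hierarchy.** Start with the region $V(G)$ and mark an arbitrary vertex. Once the children of a region $D$ are defined, its *class* $\mathcal K_D$ consists of the demands whose support lies in $G_D$ but in no $G_{D'}$ for a child $D'$. In each non-singleton child, mark the vertices with ports and the terminals of $\mathcal K_D$, and continue recursively. Every demand belongs to exactly one class. Let $\alpha_D$ be the load of $\mathcal K_D$, so that $\sum_D\alpha_D=\alpha$.

Consider a demand of $\mathcal K_D$ with a terminal in a non-singleton child $D'$. Its support contains an edge of $B_{D'}$. If that edge is in $T^*$, the support contains a cycle through it, which crosses its fundamental cycle again. Either way, the support contains an edge of $T\cap B_{D'}$. So there are at most $4RM$ such demands.

Thus every region has $O(RM)$ marked vertices. We can use one value $Q=(Rc)^{O(1)}$, and one value $A=O(\log^5(Rc))$, in all applications of Lemma 3.

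**The recursion.** Each non-singleton region $D$ receives a *pool* of unit demands between vertices with ports. The pool of $V(G)$ is empty. We process regions from the top down, as follows.

1. Apply Lemma 3 to the pool of $D$, with the children as cells and $\lambda=1$.
2. Apply Lemma 3 to $\mathcal K_D$, with the finer partition and $\lambda=\lambda_0$.

In both steps all terminals are singleton cells, by the choice of marked vertices. Every resulting jump is added to the pool of its cell. When the recursion ends, substituting walks for jumps gives a walk for every demand.

**The loads.** Fix an edge $e$. Let $D_0\supset D_1\supset\dots\supset D_h$ be the regions of the hierarchy whose graphs contain $e$. The pool of $D_t$ comes from step 1 at $D_{t-1}$ and step 2 at $D_{t-2}$. Let $\beta_t$ be the load on $e$ of the fractional routing of this pool supplied by Lemma 3. Omitting terms with negative indices,
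$$\beta_t\le\beta_{t-1}+\lambda_0\alpha_{D_{t-2}}(e)+A\cdot\mathrm{new}_{D_{t-1},D_t}(e)+A\cdot\mathrm{new}_{D_{t-2},D_t}(e).$$

By Lemma 1, a face that stops being inner never becomes inner again. So each of the two faces of $e$ is counted at most three times over all $t$, and
$$\beta_h\le\lambda_0\sum_{t\le h-2}\alpha_{D_t}(e)+6A.$$

The edge $e$ appears in plans only in step 1 at $D_h$ and in step 2 at $D_h$ and $D_{h-1}$. Its final load is therefore at most $\lambda_0\alpha(e)+9A$, plus the permanently routed units. On the original edges this is $O(c+\log^5(Rc))$. Contracting the new edges proves Theorem 2. ∎

## 5 Combining the Scales

We now prove Theorem 1. We may assume that the graph is connected and that the flows are acyclic, so that capacities can be capped at $k$. Replace each edge $e$ by $c(e)$ parallel edges that share its flow equally.

Let $X$ be the dual of the resulting graph, with its unweighted metric $d$. All loads are at most 1, so the phase $\phi$ is 1-Lipschitz. The two faces incident with an original edge $e$ are at distance at most $c(e)$. By Observation 1, it suffices to find a lift $u$ of $\phi$ with
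$$\|u(x)-u(y)\|=O\big(j\cdot d(x,y)+\log^{(j)}k\big)\qquad\text{for all }x,y.\tag{1}$$

**Definition 3.** Let $Z\subseteq V(X)$. A map $\psi:Z\to\mathbb T$ is *$(L,r)$-tame* if its restriction to every subset of diameter at most $r$ has an $L$-Lipschitz lift. Distances are always measured in $X$.

Sums and differences of maps that are tame at scale $r$ are tame at scale $r$, and the Lipschitz constants add. We need three lemmas. The first is proved in Section 5.1, and the other two in Section 7.

**Lemma 4 (Coarse Lifting).** *Let $r\ge2$. On every set $S$ of diameter at most $r$, the phase $\phi$ has a lift with $\|u(x)-u(y)\|=O(d(x,y)+\log^5r)$.*

**Lemma 5 (Patching Lemma).** *Let $L,r\ge1$. If $\psi:Z\to\mathbb T$ is $(L,r)$-tame and $|\psi|\le Lr$ everywhere, then $\psi$ has an $O(L)$-Lipschitz lift on $Z$, whose norm is $O(Lr)$ everywhere.*

**Lemma 6 (Smoothing Lemma).** *For every $r\ge1$ there is an $(O(1),r)$-tame map $\phi_r:V(X)\to\mathbb T$ with $|\phi_r-\phi|=O(r)$ everywhere.*

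Put $r_i=(\log^{(i)}k)^5$. Then $r_{i+1}\le r_i$ and $\log^5r_i=O(r_{i+1})$. Also $r_{j+1}=O(\log^{(j)}k)$.

**Claim 1.** *The map $\phi_{r_{i+1}}$ is $(O(1),r_i)$-tame.*

*Proof.* Let $S$ have diameter at most $r_i$, and write $r=r_{i+1}$. Lemma 4 gives a lift $u$ of $\phi$ on $S$ with $\|u(x)-u(y)\|=O(d(x,y)+r)$.

Take the cover of Fact 4 with $\sigma=r$. For each set $U$ meeting $S$, choose $p_U\in U\cap S$ and put $\chi_U(x)=\max\{0,1-d(x,U)/r\}$. On $S$, define
$$v(x)=\frac{\sum_U\chi_U(x)\,u(p_U)}{\sum_U\chi_U(x)}.$$
At most $q$ weights are nonzero at $x$, and their sum is at least 1. The corresponding values $u(p_U)$ are within $O(r)$ of $u(x)$, and the normalized weights are $O(1/r)$-Lipschitz. Hence $\|v-u\|=O(r)$ and $v$ is $O(1)$-Lipschitz.

The map $\phi_r-v \bmod\mathbb Z^k$ is thus $(O(1),r)$-tame on $S$ and bounded by $O(r)$. By Lemma 5 it has an $O(1)$-Lipschitz lift. Adding $v$ gives such a lift of $\phi_r$ on $S$. ∎

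Now write
$$\phi=\phi_{r_0}+\sum_{i=0}^{j}\big(\phi_{r_{i+1}}-\phi_{r_i}\big)+\big(\phi-\phi_{r_{j+1}}\big).$$

The first term is $(O(1),r_0)$-tame and bounded by $k\le r_0$. By Claim 1 and Lemma 6, the $i$-th summand is $(O(1),r_i)$-tame and bounded by $O(r_i)$. So Lemma 5 gives each of these $j+2$ maps an $O(1)$-Lipschitz lift. The last term has a lift of norm $O(r_{j+1})$ everywhere. The sum of all these lifts satisfies (1).

**Running time.** The graph $X$ has polynomial size, and Facts 1–5 have polynomial-time constructions, with randomization in Fact 2. The hierarchy of Section 4 has polynomial size. So does each pool, after discarding demands with equal endpoints, because its fractional loads are polynomially bounded. Local lifts are needed only on neighborhoods of cover sets, and their construction is nested to constant depth. This completes the proof of Theorem 1. ∎

**The corollaries.** The optimal congestion has the form $\theta=a/c(e)$ for an edge $e$ and an integer $a\le k$. Find the least such $\theta$ for which the capacities $\lfloor\theta c(e)\rfloor$ admit a fractional routing. This value is at most the optimum. Deleting edges of capacity zero and applying Theorem 1 proves Corollary 1. For Corollary 2, apply Theorem 1 with capacities $\lceil\Gamma c(e)\rceil$.

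### 5.1 Lifting on a Ball: Proof of Lemma 4

Let $R=\lceil2r\rceil$, and restrict $X$ to the ball of radius $R$ around a point of $S$. Distances between points of $S$ do not change. Apply Fact 5 to this ball with $\rho=\lceil\log^5R\rceil$, and choose a shortest path tree in each cluster.

Let $v$ vanish at the roots of these trees and satisfy $\nabla v=f$ on their edges. Then $\|v\|\le\rho$. The routing $f'=f-\nabla v$ vanishes on the trees and has loads at most $3\rho$. Its phase $\phi-v$ is constant on each cluster.

Contract the trees, and delete loops and duplicate edges. The resulting graph $X'$ is simple and has radius at most $R$. By Theorem 2, its dual has an integral routing with loads $O(\rho+\log^5(R\rho))=O(\rho)$. By Observation 1, the phase $\phi-v$ has a lift $u'$ on $X'$ that changes by $O(\rho)$ across each edge.

Then $u=u'+v$ is a lift of $\phi$ on the ball. For $x,y\in S$, Fact 5 gives
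$$\|u(x)-u(y)\|\le O(\rho)\lceil d(x,y)/\rho\rceil+2\rho=O(d(x,y)+\log^5r).\qquad∎$$

## 6 The Splitting Lemma: Proof of Lemma 3

In this section $C$ always denotes a non-singleton cell. An *interval* of $C$ is a nonempty proper set $I$ of cyclically consecutive ports. It is bounded by two arcs. For weights $\mu$ on pairs of ports, let $\mu(I)$ be the total weight of the pairs with exactly one port in $I$.

Decompose the fractional routing into paths, and cut them at the edges of $F$. No terminal lies in $C$, so every piece inside $G_C$ joins two ports. Let $\mu_C$ be the resulting weights on pairs of ports. Set $\gamma=1$ when proving the case $\lambda=1$, and $\gamma=\lceil\log Q\rceil$ otherwise.

**Step 1: Replacing the cells.** Number the $O(R)$ ports of $C$ in cyclic order, and regard a pair $p<p'$ as a point of a square grid. Each point lies in $O(\log^2R)$ products of dyadic intervals. The pairs separated by an interval form a disjoint union of $O(\log^2R)$ such products.

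Applying Fact 3 to $\mu_C/\gamma$ gives nonnegative integer weights $z$ such that
$$|\gamma z(I)-\mu_C(I)|\le A_1\qquad\text{for every interval }I,$$
where $A_1=O(\gamma\log^4R)$ is an integer and $A_1\ge\gamma$.

Build a plane graph $H_C$ as follows. Place one vertex per port on a circle, and join consecutive vertices by circle edges of capacity $A_1$. For each pair with $z(p,p')>0$, draw a straight chord of capacity $\gamma z(p,p')$. Put a vertex at every crossing. The graph $H_C$ has $O(R^4)$ edges.

A cut of $H_C$ with connected sides separates either no ports or an interval $I$. In the latter case it contains two circle edges and an edge of every chord separated by $I$. Its capacity is then at least $\gamma z(I)+2A_1\ge\mu_C(I)$. By Fact 1, $\mu_C$ can be routed fractionally in $H_C$.

Conversely, a generic straight line through the two circle edges bounding $I$ gives a cut of capacity exactly
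$$\gamma z(I)+2A_1\le\mu_C(I)+3A_1.\tag{2}$$

Let $H$ be obtained from $G_D$ by replacing each $G_C$ with $H_C$ and giving each $e\in F$ capacity $\lceil\beta(e)\rceil+\gamma$. This is a plane graph with $Q^{O(1)}$ edges, and its capacities are integers that are at least $\gamma$. Substituting the routings of the $\mu_C$ shows that the demands can be routed fractionally in $H$.

**Step 2: Rounding.** In the general case, Fact 2 gives an integral routing in $H$ with congestion at most an absolute constant $\lambda_0$.

Suppose instead that all terminals lie on the outer face of $G_D$. They then lie on the outer face of $H$. Call a vertex *odd* if its incident capacities and demands have an odd sum. The number of odd vertices is even, and no crossing is odd.

The circle edges and $F$ form a connected subgraph containing all vertices other than the crossings. So this subgraph has an edge set whose odd-degree vertices are exactly the odd vertices. Raise the capacities of these edges by 1. Fact 1 now gives an integral routing within the new capacities, and the cut in (2) has gained at most 2.

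In either case, replace each maximal subpath inside $H_C$ by a jump. This yields plans that satisfy property 1. Let $\nu_C$ count the jumps between each pair of ports. A jump separated by $I$ comes from a subpath that crosses the cut in (2). Hence
$$\nu_C(I)\le\lambda\mu_C(I)+O(A_1)\qquad\text{for every interval }I.\tag{3}$$

**Step 3: Removing the error between old arcs.** Call an interval of $C$ *old* if both of its bounding arcs follow faces that are not inner for $D$. By Lemma 2, each cell has $O(1)$ old intervals.

Let $I$ be old. Its two bounding arcs lie on the outer face of $G_D$. Draw a curve between them through the cell, and close it up through that face. This closed curve separates the ports in $I$ from the other ports of $C$. It meets no edge of $F$ and no other cell. A plan therefore changes sides exactly when it makes a jump in $C$ that is separated by $I$.

Let $\pi(I)$ be the number of demands whose terminals lie on different sides. The fractional routing shows that $\mu_C(I)\ge\pi(I)$.

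Suppose $\nu_C(I)>\lambda\mu_C(I)$. Then $\nu_C(I)>\pi(I)$, so some plan changes sides at least twice. Take two consecutive changes. The first is a jump starting at a port $p$, and the second is a jump ending at a port $p'$ on the same side as $p$. Replace the part of the plan from $p$ to $p'$ by the single jump $(p,p')$. This has the following effects.

- The count $\nu_C(I)$ drops by 2.
- No count $\nu_C(I')$ for an old interval $I'$ increases. Indeed, if $I'$ separates $p$ from $p'$, then the deleted part contained a jump separated by $I'$.
- Every other count in $C$ increases by at most 1.
- Outside $C$, edges and jumps are only deleted.

Repeat this as long as possible. By (3), each cell is shortcut $O(A_1)$ times. For a suitable $A=O(A_1)=O(\log^5Q)$, property 1 still holds, and
$$\nu_C(I)\le\begin{cases}\lambda\mu_C(I)&\text{if }I\text{ is old},\\ \lambda\mu_C(I)+A&\text{otherwise.}\end{cases}\tag{4}$$

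**Step 4: Routing the jumps.** Give each $e\in G_C$ capacity $\lambda\beta(e)+A\cdot\mathrm{new}_{D,C}(e)$. Consider a cut of $G_C$ that has connected sides and separates some ports. By planarity, the ports on one side form an interval $I$. The original fractional routing shows that the sum of $\beta$ over the cut is at least $\mu_C(I)$.

Each arc bounding $I$ is a walk from one side of the cut to the other, so it contains an edge of the cut. If $I$ is not old, one of these arcs follows a face that is inner for $D$ and not for $C$. The corresponding cut edge has extra capacity at least $A$.

By (4), the jumps satisfy the cut condition in $G_C$. Their endpoints lie on its outer face, so Fact 1 gives property 2. ∎

## 7 The Patching and Smoothing Lemmas

Write $U^t$ for the set of vertices within distance $t$ of $U$. In the cover of Fact 4, the sets $U^{3\sigma}$ belonging to one family are pairwise disjoint.

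### 7.1 Patching: Proof of Lemma 5

We need to interpolate between integer vectors. Write $z\in\mathbb Z^k$ as a list of $\|z\|$ signed unit vectors, sorted by coordinate. For an integer $t\ge0$, let $\mathrm{tr}(z,t)$ be the sum of the first $t$ entries, or $z$ itself if $t\ge\|z\|$. Changing one coordinate of $z$ by 1 inserts or deletes one entry of the list. Hence
$$\|\mathrm{tr}(z,t)-\mathrm{tr}(z',t')\|\le2\|z-z'\|+|t-t'|.\tag{5}$$

Take the cover with $\sigma=r/(\kappa+6)$, so that every $U^{3\sigma}$ has diameter at most $r$. Let $u_0$ be a lift of $\psi$ of norm at most $Lr$ everywhere. For each $U$, choose an $L$-Lipschitz lift $v_U$ on $Z\cap U^{3\sigma}$. Translate it by an integer vector to agree with $u_0$ at one point, so that $\|v_U\|\le2Lr$.

Put $K=(2q+1)Lr/\sigma=O(L)$. For $t=1,\dots,q$, for $U\in\mathcal U_t$ and for $y\in Z\cap U^{3\sigma}$, define
$$u_t(y)=v_U(y)+\mathrm{tr}\Big(u_{t-1}(y)-v_U(y),\ \big\lfloor K\max\{0,d(y,U)-\sigma\}\big\rfloor\Big).$$
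Elsewhere let $u_t=u_{t-1}$.

Each $u_t$ is a lift of $\psi$. Its coordinates lie between those of $u_{t-1}$ and $v_U$, so $\|u_t\|\le(2t+1)Lr$. On $U^\sigma$ we have $u_t=v_U$. On $U^{3\sigma}\setminus U^{2\sigma}$ we have $u_t=u_{t-1}$, by the choice of $K$.

Fix distinct $y,y'\in Z$ at distance $\delta\ge1$, and put $\Delta_t=\|u_t(y)-u_t(y')\|$. If $\delta>\sigma$, then $\Delta_q=O(Lr)=O(L\delta)$.

Otherwise, at each step either both values are unchanged or both points lie in the same $U^{3\sigma}$. By (5),
$$\Delta_t\le2\Delta_{t-1}+3L\delta+K\delta+1.$$
For some $t$, the point $y$ lies in a set $U\in\mathcal U_t$. Both points are then in $U^\sigma$, so $\Delta_t\le L\delta$. Since $q$ is constant, $\Delta_q=O(L\delta)$. Thus $u_q$ is the required lift. ∎

### 7.2 Smoothing: Proof of Lemma 6

Take the cover with $\sigma=r$, and let $Z_t$ be the union of the sets in its first $t$ families. We construct $(O(1),r)$-tame maps $\psi_t:Z_t\to\mathbb T$ with $|\psi_t-\phi|=O(r)$. We start with the empty map and finish with $\phi_r=\psi_q$. The constants grow at each step, but there are only $q$ steps.

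For $U\in\mathcal U_t$, choose $p\in U$. Since $\phi$ is 1-Lipschitz, the map $\psi_{t-1}-\phi(p)$ is bounded by $O(r)$ on $Z_{t-1}\cap U^{3r}$. It is also $(O(1),r)$-tame. By Lemma 5, it has an $O(1)$-Lipschitz lift $v_U$ on that set, of norm $O(r)$.

Let $\chi_U$ be a $(1/r)$-Lipschitz function of $d(\cdot,U)$, with values in $[0,1]$, that equals 0 on $U^r$ and 1 outside $U^{2r}$. Define
$$\psi_t=\begin{cases}\phi(p)&\text{on }U,\\ \phi(p)+\chi_Uv_U \bmod\mathbb Z^k&\text{on }Z_{t-1}\cap U^{3r}.\end{cases}$$
On the rest of $Z_{t-1}$, let $\psi_t=\psi_{t-1}$. These definitions agree where they overlap, and $|\psi_t-\phi|=O(r)$.

Let $S\subseteq Z_t$ have diameter at most $r$. If $S$ meets some $U\in\mathcal U_t$, then $S\subseteq U^r$ and $\psi_t$ is constant on $S$.

Otherwise $S\subseteq Z_{t-1}$. If $S$ meets some $U^{2r}$ with $U\in\mathcal U_t$, then $S\subseteq U^{3r}$. In that case $\chi_Uv_U$ plus a representative of $\phi(p)$ is an $O(1)$-Lipschitz lift on $S$. In the remaining case, $\psi_t=\psi_{t-1}$ on $S$. So $\psi_t$ is $(O(1),r)$-tame. ∎

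## 8 Conclusions

We showed that planar multiflows can be rounded with congestion $O(\log^*n)$. The congestion is constant once all capacities exceed any fixed iterated logarithm of $n$.

The main open question is whether the factor $\log^*n$ can be removed. Together with [Ope26], this would prove the planar case of the conjecture of [CSW13]. Our proof pays a constant at each of $O(\log^*n)$ scales, and an improvement along these lines would have to charge each part of the flow at only boundedly many scales. It also remains open whether comparable bounds hold for graphs excluding a fixed minor, where planar duality is unavailable.
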